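# Flatness of PBW degenerations of flag varieties: a complete classification

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, in every Lie type, whether the PBW degeneration of the flag variety in its Plücker embedding is flat. It is flat for all classical types and for $G_2$. It is not flat for $F_4,E_6,E_7,E_8$. In types $B$ and $D$ we also prove that all PBW degenerate flag varieties are projectively normal and arithmetically Cohen–Macaulay, with rational singularities.

## 1. Introduction

Let $\mathfrak g$ be a complex simple Lie algebra, with Bourbaki numbering. Let $\mathfrak n$ be its negative nilpotent subalgebra and $V_\lambda=U(\mathfrak n)v_\lambda$ the simple module of dominant highest weight $\lambda$. The PBW filtration $U(\mathfrak n)_{\le r}v_\lambda$ has an associated graded space $V^a_\lambda$, on which the vector group $\mathfrak n$ acts. Feigin's degenerate flag varieties [Fe] are the orbit closures
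$$\mathcal F^a_\lambda=\overline{\exp(\mathfrak n)[v_\lambda]}\subset\mathbb P(V^a_\lambda),\qquad \mathcal F^a=\overline{\exp(\mathfrak n)([v_{\omega_i}])_i}\subset\prod_i\mathbb P(V^a_{\omega_i}).$$
The basic question is whether they are flat degenerations of flag varieties. Its algebraic form is the **Cartan property**: for all dominant $\lambda,\mu$, the natural map
$$V^a_{\lambda+\mu}\to V^a_\lambda\otimes V^a_\mu,\qquad v_{\lambda+\mu}\mapsto v_\lambda\otimes v_\mu,$$
is injective.

### Previous results

The Cartan property holds in types $A$ and $C$ by Feigin–Fourier–Littelmann [FFL1, FFL2]. It holds in type $G_2$ by Gornitskii [G1], whose essential monomials for a degree-compatible order are generated in fundamental weights; see also [FFL3]. In types $A$ and $C$ the degenerate varieties are normal with rational singularities [FF, FFiL], and are Schubert varieties [CL]. Fang–Feigin–Fourier–Makhlin [FFFM] extended the type $A$ theory to a maximal prime cone of the tropical flag variety.

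In the orthogonal types, Gornitskii treated $D_4$ [G2]. Backhaus–Kus treated $B_3$, and multiples of $\omega_i$ in $B_n$ when $i\le3$ or $n\le4$ [BK]. The results for all ranks and all weights concern other filtrations [G3, M1, EFFS, Fo]. The analogous property for Demazure modules is known to fail [M2].

### New results

Choose Plücker coordinates on each $V_{\omega_i}$ adapted to the PBW filtration, and weight them by PBW degree.

**Theorem A.** *The following are equivalent.*

1. *$\mathfrak g$ has the Cartan property.*
2. *The initial ideal of the Plücker ideal of $G/B$ for the PBW weights is prime.*
3. *$\mathcal F^a$ is a flat degeneration of $G/B\subset\prod_i\mathbb P(V_{\omega_i})$.*
4. *$\mathfrak g$ has type $A_n,B_n,C_n,D_n$ or $G_2$.*

This follows from the known cases and the next two theorems.

**Theorem B.** *Types $B_n$ and $D_n$ have the Cartan property. For every dominant $\lambda$, the variety $\mathcal F^a_\lambda$ is a flat degeneration of $G[v_\lambda]$, with homogeneous coordinate ring $\bigoplus_d(V^a_{d\lambda})^*$. This ring has rational singularities. In particular $\mathcal F^a_\lambda$ is projectively normal and arithmetically Cohen–Macaulay, it has rational singularities, and $H^i(\mathcal F^a_\lambda,\mathcal O(d))=0$ for $i>0$, $d\ge0$.*

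**Theorem C.**

1. *In types $F_4$ and $E_6$, with $\theta$ the highest root, the map $V^a_{\theta+\omega_3}\to V^a_\theta\otimes V^a_{\omega_3}$ is not injective.*
2. *In types $F_4,E_6,E_7,E_8$, the multigraded Hilbert polynomials of $\mathcal F^a$ and $G/B$ differ.*
3. *In types $E_7$ and $E_8$, the Hilbert polynomials of $\mathcal F^a_{\omega_2}$ and $G[v_{\omega_2}]$ differ.*

We prove Theorem C by constructing sections with unexpectedly high order of vanishing. The proof of Theorem B uses no monomial bases. We degenerate the products of fundamental modules to the sections of a monomial ideal sheaf on a Bott–Samelson variety, and count these sections in K-theory.

## 2. Initial forms

Let $N$ be the unipotent group with Lie algebra $\mathfrak n$. Let $R_\lambda\subset\mathbb C[N]$ be the space of functions $g\mapsto\langle\phi,gv_\lambda\rangle$ with $\phi\in V_\lambda^*$. A product of spaces of functions always means the span of the products. Thus $R_\lambda R_\mu=R_{\lambda+\mu}$.

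The presentation $V_\lambda=U(\mathfrak n)/\sum_iU(\mathfrak n)f_{\alpha_i}^{\langle\lambda,\alpha_i^\vee\rangle+1}$ gives Zhelobenko's criterion:
$$f\in R_\lambda\iff \deg_s f\big(g\exp(sf_{\alpha_i})\big)\le\langle\lambda,\alpha_i^\vee\rangle\quad\text{for all }g\in N\text{ and all }i.\tag{1}$$

Write $\operatorname{ord}f$ for the order of vanishing of $f$ at $1$, and $\operatorname{in}f\in\mathbb C[\mathfrak n]$ for its lowest Taylor term. The function attached to $\phi$ has order $>r$ exactly when $\phi$ kills $U(\mathfrak n)_{\le r}v_\lambda$. Hence
$$A_\lambda:=\operatorname{span}\{\operatorname{in}f:f\in R_\lambda\}\cong(V^a_\lambda)^*.$$
Multiplication $A_\lambda\otimes A_\mu\to A_{\lambda+\mu}$ is dual to the map in the Cartan property. Put
$$A'_\lambda=\prod_iA_{\omega_i}^{\langle\lambda,\alpha_i^\vee\rangle}\subset A_\lambda .$$
The Cartan property says that $A'_\lambda=A_\lambda$ for all $\lambda$.

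The coordinate rings of $\mathcal F^a$ and $\mathcal F^a_\lambda$ are $\bigoplus_\lambda A'_\lambda$ and $\bigoplus_dA_\lambda^d$. The Rees construction for $\operatorname{ord}$ degenerates $\bigoplus R_\lambda$ flatly to $\bigoplus A_\lambda$. So the Cartan property implies that $\mathcal F^a$ and all $\mathcal F^a_\lambda$ are flat degenerations.

**Theorems B and C imply Theorem A.** The initial Plücker ideal has the Hilbert function of $G/B$ and is contained in the prime ideal of $\mathcal F^a$. Both ideals have the same dimension, because every $A_{\omega_i}$ contains $1$ and together they contain all root coordinates on $\mathfrak n$. So the initial ideal is prime exactly when the two ideals coincide. This proves (1)$\Leftrightarrow$(2).

We have just seen (1)$\Rightarrow$(3). Theorem C gives (3)$\Rightarrow$(4). Theorem B and the known cases give (4)$\Rightarrow$(1). ∎

**Restriction to a Levi subalgebra.** For a standard Levi subalgebra $\mathfrak l$, the module $U(\mathfrak l)v_\lambda$ is a sum of weight spaces of $V_\lambda$, and its own PBW filtration is the induced one. Therefore restriction of functions to $\mathfrak n\cap\mathfrak l$ maps $A_\lambda$ onto the corresponding space for $\mathfrak l$. An equality $A'_\lambda=A_\lambda$ for $\mathfrak g$ thus implies the same equality for $\mathfrak l$.

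## 3. The exceptional types

### 3.1. A function of order at least six

Let $\mathfrak g$ have type $E_6$ or $F_4$. Grade it by $\theta^\vee$, so that $\mathfrak g=\mathfrak g_{-2}\oplus\dots\oplus\mathfrak g_2$ and $\mathfrak g_{-2}=\mathbb Cf_\theta$. The weight $\theta$ is fundamental; let $\alpha$ be the corresponding simple root.

The semisimple part $L$ of the Levi subgroup is $SL(U)$, respectively $Sp(U)$, where $U=\mathbb C^6$. As an $L$-module, $\mathfrak g_{-1}$ is $\Lambda^3U$, respectively its primitive part $\Lambda_0^3U$. Its highest weight vector is $f_\alpha=e_1\wedge e_2\wedge e_3$.

Put $\mu=\omega_3$. Then $\langle\mu,\theta^\vee\rangle=2$ and $\langle\mu,\alpha^\vee\rangle=0$. On $L$, the weight $\mu$ is that of $e_1\wedge e_2$. Write the elements of $N$ as
$$\exp(\eta+tf_\theta)\,u,\qquad \eta\in\mathfrak g_{-1},\quad u\in N\cap L.$$
Put $u_i=ue_i$ and $E=\langle e_1,e_2\rangle$. Right multiplication by $\exp(sf_\alpha)$ fixes $u$ and replaces $\eta$ by $\eta+s\,u_1\wedge u_2\wedge u_3$.

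Identify $\Lambda^6U$ with $\mathbb C$. We use Hitchin's operator $K_\eta\in\operatorname{End}U$ [H], defined by
$$\langle\phi,K_\eta v\rangle=v\wedge\iota_\phi\eta\wedge\eta\qquad(\phi\in U^*).$$

**Lemma 3.1.** *Let $\zeta$ be a decomposable 3-vector with 3-plane $Z$. Then $K_\zeta=0$ and $K_{\eta+s\zeta}=K_\eta+sK'$, where $K'v\equiv(\eta\wedge\zeta)\,v\pmod Z$.*

*Proof.* We have $\iota_\phi\zeta\wedge\zeta=0$, so $K_\zeta=0$. If $\phi|_Z=0$, then $\iota_\phi\zeta=0$ and $\langle\phi,K'v\rangle=v\wedge\iota_\phi\eta\wedge\zeta$. Contracting the identity $v\wedge\eta\wedge\zeta=0$ with $\phi$ shows that this equals $\phi(v)\,\eta\wedge\zeta$. ∎

**Lemma 3.2.** *The function*
$$f=u_1\wedge u_2\wedge e_1\wedge e_2\wedge K_\eta e_1\wedge K_\eta e_2$$
*is a nonzero element of $R_{\theta+\mu}$, and $\operatorname{ord}f\ge6$.*

*Proof.* The function is linear in $u_1\wedge u_2$, so (1) holds for the simple roots of $L$. For $\alpha$, apply Lemma 3.1 with $Z=\langle u_1,u_2,u_3\rangle$. The coefficient of $s^2$ is
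$$u_1\wedge u_2\wedge e_1\wedge e_2\wedge K'e_1\wedge K'e_2.$$
After subtracting multiples of $e_1,e_2$ from the last two factors, four factors lie in $Z$. So this coefficient vanishes, and $f\in R_{\theta+\mu}$.

The function is quartic in $\eta$, and $u_1\wedge u_2\wedge e_1\wedge e_2$ vanishes to order at least two at $u=1$. Thus $\operatorname{ord}f\ge6$.

To see that $f\neq0$, take $\eta=\zeta_1+\zeta_2$, where the corresponding 3-planes $Z_1,Z_2$ are complementary and meet $E$ trivially. In type $F_4$ choose them Lagrangian. By Lemma 3.1, $K_\eta$ acts on $Z_1$ and $Z_2$ by opposite nonzero scalars. Hence $e_1,e_2,K_\eta e_1,K_\eta e_2$ are independent.

For this $\eta$, the function $f$ is a 2-form of rank two evaluated on $u_1\wedge u_2$. These bivectors span $\Lambda^2U$, respectively $\Lambda^2_0U$. A nonzero form vanishing on $\Lambda_0^2U$ has rank six, so $f\ne0$. ∎

### 3.2. Orders in the two fundamental modules

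Grade functions by *depth*, giving $\eta,t,u$ depths $1,2,0$. The function $f$ has depth $4$. For $\nu\in\{\theta,\mu\}$, the depth $h$ part of $R_\nu$ is dual to the $\theta^\vee$-eigenspace of $V_\nu$ with eigenvalue $2-h$. Let $o_\nu(h)$ be the largest order of a nonzero function in this part.

**Lemma 3.3.** *For $h=0,1,2,3,4$ respectively,*
$$o_\theta(h)\le 0,1,2,2,2,\qquad o_\mu(h)\le 2,3,3,4,4.$$

*Proof.* For $h>2$, the operator $f_\theta^{h-2}$ maps the eigenspace with eigenvalue $h-2$ onto the one with eigenvalue $2-h$. So $o_\nu(h)\le o_\nu(4-h)+h-2$, and it suffices to treat $h\le2$. Functions in $R_\theta$ do not depend on $u$, so $o_\theta(h)\le h$.

A function in $R_\mu$ is a polynomial in $\eta,t$ whose coefficients are linear forms in $u_1\wedge u_2$. The affine tangent space at $e_1\wedge e_2$ to the Grassmannian, respectively the isotropic Grassmannian, is the kernel of the surjection from $\Lambda^2U$, respectively $\Lambda_0^2U$, to $\Lambda^2(U/E)$. So a linear form has order at least two exactly when it factors through $\Lambda^2(U/E)$.

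A nonzero such form has order exactly two. Indeed, its quadratic term is a quadric of rank at least four on $\operatorname{Hom}(E,U/E)$, restricted to a subspace of codimension at most one. Hence $o_\mu(h)\le h+2$.

It remains to show that any $g\in R_\mu$ of depth $2$ and order at least $4$ is zero. Such a $g$ does not involve $t$, and it lies in $S^2\mathfrak g_{-1}^*\otimes\Lambda^2(U/E)^*$. Regard it as a section of $S^2\mathfrak g_{-1}^*\otimes\mathcal O(1)$ on the variety $\operatorname{Gr}(2,4)$ of 4-planes $W\supset E$.

By (1) and density, the quadratic form $g_W$ has in its radical all $u_1\wedge u_2\wedge u_3\in\mathfrak g_{-1}$ with $W=E\oplus\langle u_1,u_2\rangle$. Consider the map
$$q_W:\mathfrak g_{-1}\to\Lambda^3U/(\Lambda^2W\wedge U)=W\otimes\Lambda^2(U/W).$$
We claim that $q_W$ is surjective for every $W$, and that for general $W$ the above vectors span its kernel.

In type $E_6$ both claims are clear. In type $F_4$, a nonzero functional on the target is a decomposable 3-form. The nonzero 3-forms vanishing on $\Lambda^3_0U$ are products of the symplectic form with a 1-form, and these are not decomposable. This proves surjectivity. A general $W$ is nondegenerate, and then the above vectors span $\Lambda^2_0W\otimes W^\perp$. This has dimension $10=14-4$, as required.

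So $g$ is a section of the subbundle $S^2W^*\otimes\mathcal O(-1)$. We have $W\cong\mathcal O^2\oplus\mathcal S$, where $\mathcal S$ is the tautological bundle. The subbundle is therefore a sum of copies of $\mathcal O(-1)$, $\mathcal S$ and $\mathfrak{sl}(\mathcal S)$. None of these has a nonzero section, so $g=0$. ∎

### 3.3. Proof of Theorem C

Grade $\mathbb C[\mathfrak n]$ by $w=2\cdot\text{degree}-\text{depth}$. Lemma 3.3 gives $w\le2$ on $A_\theta$ and $w\le5$ on $A_\mu$. But $w(\operatorname{in}f)\ge8$. Hence $\operatorname{in}f\notin A_\theta A_\mu$, which proves (1).

Let $\rho=\sum\omega_i$ and $\lambda=d(\theta+\mu)+e\rho$. On $A'_\lambda$ we have $w\le7d+Ce$ for a constant $C$. The element $(\operatorname{in}f)^d\in A_\lambda$ has $w\ge8d$. Thus $A'_\lambda\ne A_\lambda$ whenever $d>Ce$. This includes weights with all coordinates arbitrarily large, so the Hilbert polynomials differ. Restriction to the Levi subalgebra $E_6$ gives the same conclusion for $E_7$ and $E_8$. This proves (2).

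For (3), Levi restriction reduces us to showing that $A_{\omega_2}^{2d}\neq A_{2d\omega_2}$ in type $E_7$, for all $d\ge1$. Grade $\mathfrak g$, and define depth, by the coefficient of $\alpha_2$. The Levi subgroup has semisimple part $SL_7$, with $\mathfrak g_{-1}=\Lambda^3\mathbb C^7$ and $\dim\mathfrak g_{-2}=7$.

Let $\delta(\eta)$ be the $SL_7$-invariant of degree seven on $\Lambda^3\mathbb C^7$ [SK]. Each index occurs exactly three times in each of its monomials. The coefficient of $\eta_{123}^3$ is an $SL_4$-invariant quartic on $\Lambda^3\mathbb C^4$, so it is zero. Thus $\delta$ has degree at most two along every decomposable direction. By (1), $\delta\in R_{2\omega_2}$, and hence $\delta\in A_{2\omega_2}$.

Functions in $R_{\omega_2}$ depend only on $\mathfrak g_{-1}\oplus\mathfrak g_{-2}$, so degree is at most depth on $A_{\omega_2}$. Suppose that a function in $R_{\omega_2}$, dual to a weight space of weight $\nu$, has order and depth both equal to $h$. Then it does not involve the coordinates of $\mathfrak g_{-2}$, so its functional is killed by every $f_\beta\in\mathfrak g_{-2}$.

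This forces $(\nu,\beta)\ge0$ for these seven roots $\beta$. Their sum is a positive multiple of $\omega_2$. Normalizing roots to have square length two, we get
$$0\le(\nu,\omega_2)=\tfrac72-h,$$
so $h\le3$. Consequently, an element of $A_{\omega_2}^{2d}$ whose degree equals its depth has degree at most $6d$. The element $\delta^d$ has degree and depth $7d$, so $\delta^d\notin A_{\omega_2}^{2d}$. ∎

## 4. The orthogonal types: reduction to a dimension count

From now on $\mathfrak g$ has type $D_n$ or $B_n$. Put $m=n$ in type $D_n$ and $m=n+1$ in type $B_n$. Let $\varpi_k=\varepsilon_1+\dots+\varepsilon_k$, and consider weights
$$\lambda=\sum_{k<n}a_k\varpi_k+a_n\omega_n,\qquad a_k\in\mathbb Z_{\ge0}.\tag{2}$$
In type $B$ these are all the dominant weights. In type $D$ they are all the dominant weights up to the diagram automorphism.

Take a basis $e_i,f_i$ ($1\le i\le n$) of the vector representation consisting of hyperbolic pairs. In type $B$ add an orthogonal unit vector $e_0$. Write elements of $N$ as $g_1g_2$, where $g_2\in GL_n$, $g_1$ lies in the complementary unipotent radical, and
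$$g_2e_i=e_i+\sum_{l>i}x_{il}e_l,\qquad g_1e_i=e_i+y_ie_0+\sum_l\big(z_{il}-\tfrac12y_iy_l\big)f_l .$$
Here $z$ is skew-symmetric. In type $D$ all terms involving $y$ are omitted. In type $B$ set $z_{i,n+1}=y_i$, so that $z$ is a skew $m\times m$ matrix in both types.

When $k$ is fixed, $x_l,z_l,y$ denote columns truncated to the first $k$ rows. Let $z^{(k)}$ be the upper left $k\times k$ block of $z$. We define four spaces, counting the empty minor and the empty Pfaffian as $1$.

* $P_k$ is the span of the principal Pfaffians of $z^{(k)}$.
* For $k<n$, $M_k$ is the span of all minors of the $k$-row matrix $[z_1,\dots,z_m,x_n,\dots,x_{k+1}]$.
* $\mathcal L_k$ is the space of linear combinations of minors of a general $k\times k$ matrix that vanish on all skew matrices.
* For a symmetric $k\times k$ matrix $Q$, $U_k(Q)=\{d\ell_{z^{(k)}}(Q):\ell\in\mathcal L_k\}$.

Finally put
$$Q_k=yy^T+\sum_{l=k+1}^n(x_lz_l^T+z_lx_l^T).$$

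**Lemma 4.1.** *We have $A_{\omega_n}=P_m$, and $M_k+U_k(Q_k)\subset A_{\varpi_k}$ for $k<n$.*

*Proof.* The Pfaffians are the usual spinor coordinates. So $R_{\omega_n}=P_m$, and this space is graded.

The space $R_{\varpi_k}$ is spanned by the Plücker coordinates of $\langle ge_1,\dots,ge_k\rangle$. Row reduce its matrix to $[I\,|\,X'\,|\,y'\,|\,T\,|\,Z']$, where $T$ consists of the columns $f_1,\dots,f_k$. The linear terms of $X',y',T,Z'$ are the corresponding blocks of $x,y,z$.

Take a combination of $d\times d$ minors of $[X'|y'|T|Z']$. It has order at least $d$, and its degree $d$ part is the same combination of minors in $x,y,z$. This gives $M_k\subset A_{\varpi_k}$.

Isotropy says that $T=T_0-\frac12Q'$, where $T_0$ is skew and
$$Q'=y'y'^T+X'Z'^T+Z'X'^T=Q_k+\text{higher terms}.$$
The space $\mathcal L_k$ is graded. If $\ell\in\mathcal L_k$ has degree $d$, then $\ell(T_0)=0$. So $\ell(T)$ has order at least $d+1$, and its degree $d+1$ part is $-\frac12d\ell_{z^{(k)}}(Q_k)$. ∎

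**Lemma 4.2.** *For $k<n$ and $w=z_{k+1}$, we have $M_k+U_k(ww^T)=M_k+P_{k+1}^2$.*

*Proof.* In type $B_k$, the vector $e_1\wedge\dots\wedge e_k$ has highest weight $2\omega_k$. So the identity $R_{\omega_k}^2=R_{2\omega_k}$ says that $P_{k+1}^2$ is spanned by the minors of $[w\,|\,z^{(k)}-\frac12ww^T]$. Since $ww^T$ has rank one, the elements of $P_{k+1}^2$ are the sums
$$\ell(z^{(k)})+h-\tfrac12d\ell_{z^{(k)}}(ww^T).$$
Here $\ell$ is any combination of minors, and $h$ is a combination of minors of $[w\,|\,z^{(k)}]$ that use the column $w$. In particular $U_k(ww^T)\subset P_{k+1}^2$.

The space $P_{k+1}^2$ is graded by degree in $w$, and the three summands have degrees $0,1,2$. Homogeneous elements of degree $0$ or $1$ lie in $M_k$. For those of degree $2$ we have $\ell\in\mathcal L_k$, so they lie in $U_k(ww^T)$. ∎

For $\lambda$ as in (2), define
$$\bar A_\lambda=P_m^{a_n}\prod_{k<n}(M_k+P_{k+1}^2)^{a_k}.$$
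The main step is the following count, proved in Sections 5 and 6.

**Proposition 4.3.** $\dim\bar A_\lambda=\dim V_\lambda$.

**Proof of the Cartan property.** For $s\in\mathbb C$ put
$$Q_k(s)=s^{n-k}Q_k+2\sum_{l=k+1}^ns^{l-k-1}z_lz_l^T,\qquad A_\lambda(s)=P_m^{a_n}\prod_{k<n}\big(M_k+U_k(Q_k(s))\big)^{a_k}.$$
The space $A_\lambda(s)$ is the image of a linear map depending polynomially on $s$. By Lemma 4.2, $A_\lambda(0)=\bar A_\lambda$.

For $s\ne0$, let $\sigma_s$ be the automorphism $x_{il}\mapsto x_{il}+s^{l-n-1}z_{il}$. It preserves $P_m$, and it preserves each $M_k$ because it acts by column operations. It sends $s^{n-k}Q_k$ to $Q_k(s)$. So $\sigma_s^{-1}A_\lambda(s)$ is independent of $s\neq0$, and Lemma 4.1 gives
$$\sigma_s^{-1}A_\lambda(s)\subset A_{\omega_n}^{a_n}\prod_{k<n}A_{\varpi_k}^{a_k}\subset A_\lambda .\tag{3}$$
By semicontinuity of rank and Proposition 4.3, the left side has dimension at least $\dim V_\lambda$. Both inclusions are therefore equalities.

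This settles type $B$. In type $D$, using the diagram automorphism, it remains only to prove
$$A_{\omega_{n-1}}A_{\omega_n}=A_{\varpi_{n-1}}.$$

Put $k=n-1$. Let $S=\Lambda\mathbb C^k$ be the spin module of $\mathrm{Spin}_{2k}$, with exterior generators $b_1,\dots,b_k$. Let $\psi=\exp(z^{(k)})\in S$. Then $A_{\omega_n}$ is spanned by the coordinates of $\psi+z_n\wedge\psi$. By the diagram automorphism, $A_{\omega_{n-1}}$ is spanned by the coordinates of $\psi+x_n\wedge\psi$.

We have $\mathbb C^k\wedge\psi=\mathbb C^{2k}\cdot\psi$ for Clifford multiplication. So the dimension of $A_{\omega_{n-1}}A_{\omega_n}$ is that of the span of all tensors
$$(\psi+v\psi)\otimes(\psi+v'\psi),\qquad\psi\text{ an even pure spinor},\quad v,v'\in\mathbb C^{2k}.$$
This span is $\mathrm{Spin}_{2k}$-stable. It contains the highest weight vectors
$$1\otimes1,\quad b_k\otimes b_k,\quad 1\otimes b_k,\quad b_k\otimes1,\quad b_k\otimes b_{k-1}-b_{k-1}\otimes b_k .$$
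They generate the two halves of $\Lambda^k\mathbb C^{2k}$, two copies of $\Lambda^{k-1}\mathbb C^{2k}$, and $\Lambda^{k-2}\mathbb C^{2k}$. The total dimension is $\binom{2k+2}{k}=\dim V_{\varpi_{n-1}}$, as required. ∎

## 5. A monomial ideal on a Bott–Samelson variety

### 5.1. The variety

The following tower is an orthogonal analogue of those in [FF, FFiL]. We realize it in a group of larger rank, following the idea of [CL].

Take an orthogonal space with hyperbolic basis $e_i,f_i$, $1\le i\le2m$. Let $OG_i$ be the variety of maximal isotropic subspaces of $\langle e_1,\dots,e_i,f_1,\dots,f_i\rangle$ in the family of $\langle e_1,\dots,e_i\rangle$. Put $c_i=m+n-i$.

Let $X$ parametrize collections of $i$-dimensional spaces $V_{i,c}$, for $1\le i\le n$ and $i\le c\le c_i$, such that
$$V_{i,i}\in OG_i,\qquad V_{i-1,c}\subset V_{i,c},\qquad V_{i,c}\subset V_{i,c-1}\oplus\mathbb Cf_c\quad(c>i).$$
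Here $V_{0,c}=0$. Write
$$G_i=V_{i,i},\qquad K_i=V_{i,i+1},\qquad F_i=V_{i,c_i}.$$
The space $G_{i+1}$ is the unique member of $OG_{i+1}$ containing $K_i$. In type $B$ we use this to define $G_{n+1}$.

Choosing the spaces row by row exhibits $X$ as a tower of $\mathbb P^1$-bundles, one for each pair $(i,c)$ with $c>i$. It is a Bott–Samelson variety of type $D_{2m}$. To see this, put
$$\tilde V_{i,c}=V_{i,c}\oplus\langle f_{c+1},\dots,f_{2m}\rangle .$$
Start from the flag formed by the $\tilde V_{0,c}$ with $c\ge2$ and the two maximal isotropic spaces $\tilde G_0=\tilde V_{0,0}$ and $\tilde G_1$. For $c\ge i+2$, step $(i,c)$ replaces $\tilde V_{i-1,c-1}$ by $\tilde V_{i,c}$. Step $(i,i+1)$ replaces $\tilde G_{i-1}$ by $\tilde G_{i+1}$. Each step changes one member of the flag arbitrarily, which is the gallery description of a Bott–Samelson variety.

The boundary divisors
$$\partial_{i,c}=\{V_{i,c}=V_{i-1,c-1}\oplus\mathbb Cf_c\}\qquad(c>i)$$
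have simple normal crossings. We say that $\partial_{i,c}$ lies in column $c$.

We use the following theorem of Lakshmibai–Littelmann–Magyar [LLM].

> **(LLM)** On a Bott–Samelson variety, each step $b$ gives a map to a variety $G/P_b$ with $P_b$ maximal. Let $\mathcal O_b$ be the pullback of the ample generator. If all $r_b\ge0$, then $\bigotimes\mathcal O_b^{r_b}$ has no higher cohomology, and its sections are spanned by products of sections pulled back from the $G/P_b$.

Let $L_k=\det F_k^*$ for $k<n$. Let $\gamma_k$ be the spinor line bundle of $G_k$, so that $\gamma_1$ is trivial. The bundles $L_k$, and $\gamma_k$ for $k\ge2$, are among the $\mathcal O_b$. They satisfy
$$\det G_k^*=\gamma_k^2,\qquad\det K_k^*=\gamma_k\gamma_{k+1}.$$

Let $\mathbb A\subset X$ be the open set where each $V_{i,c}$ is a graph over $\langle e_1,\dots,e_i\rangle$. It is the affine space with coordinates $x,z$. Namely, $V_{i,c}$ is the graph of the first $i$ rows and first $c$ columns of $[z_1,\dots,z_m,x_n,\dots,x_2]$.

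Let $\Lambda_k$ be the zero divisor of the Plücker coordinate of $F_k$ that equals $1$ on $\mathbb A$. Let $\Gamma_k$ be that of the spinor coordinate of $G_k$ that equals $1$ on $\mathbb A$. By (LLM), for nonnegative $p_k,q_k$ we have an equality of spaces of functions on $\mathbb A$:
$$H^0\Big(X,\mathcal O\big(\textstyle\sum p_k\Lambda_k+\sum q_k\Gamma_k\big)\Big)=\prod M_k^{p_k}\prod P_k^{q_k}.\tag{4}$$

The projection $V_{k,c}\to V_{k,c-1}$ along $f_c$ respects the flags $V_{\bullet,c}$ and $V_{\bullet,c-1}$. On the $i$th graded piece it vanishes exactly on $\partial_{i,c}$, to first order. So its determinant has divisor $\sum_{i\le k}\partial_{i,c}$. The determinants of $K_k\to G_k$ and $F_k\to K_k$ therefore have divisors
$$\Delta_k=\sum_{i\le k}\partial_{i,k+1},\qquad\Delta_k'=\sum_{c=k+2}^{c_k}\sum_{i\le k}\partial_{i,c}.$$
Linearly equivalent divisors supported off $\mathbb A$ are equal. Hence
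$$\Delta_k=\Gamma_{k+1}-\Gamma_k,\qquad\Delta_k'=\Lambda_k-\Gamma_k-\Gamma_{k+1}.\tag{5}$$

### 5.2. The ideal

For $j=(j_1,\dots,j_{n-1})$ with integers $0\le j_k\le a_k$, put
$$B_j=a_n\Gamma_m+\sum_{k<n}\big((a_k-j_k)\Lambda_k+2j_k\Gamma_{k+1}\big)=B_0+\sum_{k<n}j_k(\Delta_k-\Delta'_k).$$
Let $\mathcal J_\lambda=\sum_j\mathcal O(B_j)$, a subsheaf of the sheaf of rational functions. Up to a line bundle, it is a monomial ideal in the equations of the boundary divisors. By (4),
$$\bar A_\lambda=\sum_jH^0(X,\mathcal O(B_j)).$$
Define classes in the Grothendieck ring $K(X)$ by
$$\kappa_k=L_k^{a_k}+(1-\gamma_k\gamma_{k+1}^{-1})\sum_{r=1}^{a_k}L_k^{a_k-r}\gamma_{k+1}^{2r}.$$

**Lemma 5.1.** *We have $H^0(X,\mathcal J_\lambda)=\bar A_\lambda$ and $H^{>0}(X,\mathcal J_\lambda)=0$. Moreover,*
$$\dim\bar A_\lambda=\chi\big(X,\ \gamma_m^{a_n}\kappa_1\cdots\kappa_{n-1}\big).$$

*Proof.* Order the tuples $j$ lexicographically. We claim that
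$$\mathcal O(B_j)\cap\sum_{j'<j}\mathcal O(B_{j'})=\sum_{k:\,j_k>0}\mathcal O(B_j-\Delta_k).\tag{6}$$

Lowering $j_k$ by one changes $B_j$ to $B_j-\Delta_k+\Delta'_k$. This proves the inclusion $\supset$.

Conversely, let $j'<j$, with first difference in position $k$. Then $j_k>0$. The divisor $\Delta_l$ lies in column $l+1$, and $\Delta_l'$ lies in later columns. So the part of $B_j-B_{j'}$ in column $k+1$ is $(j_k-j'_k)\Delta_k\ge\Delta_k$. Thus $\mathcal O(B_j)\cap\mathcal O(B_{j'})\subset\mathcal O(B_j-\Delta_k)$. Intersection distributes over sums of monomial ideals, which proves (6).

So the lexicographic partial sums filter $\mathcal J_\lambda$, with quotients $\mathcal O(B_j)|_{C_j}$, where
$$C_j=\bigcap_{k:\,j_k>0}\Delta_k,\qquad C_0=X.$$
The $\Delta_k$ are parts of a simple normal crossings divisor and have no common components. Hence $C_j$ is a complete intersection.

The Koszul resolution of $\mathcal O(B_j)|_{C_j}$ consists of the bundles $\mathcal O(B_j-\sum_{k\in I}\Delta_k)$ with $I\subset\{k:j_k>0\}$. By (5), each of these divisors is a nonnegative combination of the $\Lambda_k$ and $\Gamma_k$. By (LLM), none has higher cohomology. Therefore $\mathcal O(B_j)|_{C_j}$ has no higher cohomology, and all its sections lift to $H^0(X,\mathcal O(B_j))$.

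Induction along the filtration gives the first two assertions. Summing the classes of the Koszul complexes over $j$ gives the formula. ∎

## 6. The Euler characteristic

Let $X_k$ be the variety defined like $X$, but using only the rows $i\ge k$. It is a smooth tower of projective bundles over $OG_k$, and $X_1=X$. The class $\kappa_k$ is defined on $X_k$. Let $p:X_k\to X_{k+1}$ forget row $k$.

Write $s_\mu$ for the Schur operations in K-theory. If $\mu$ has at most $k$ parts and $u$ is a line bundle, then
$$s_\mu(W-u)=\sum_{i=0}^k(-u)^is_{\mu/(1^i)}(W).\tag{7}$$
Here $s_{\mu/(1^k)}=s_{\mu-(1^k)}$, which is read as $0$ when $\mu_k=0$.

We also use the standard formulas for the blow-up $b$ of a smooth center $\Sigma$ of codimension $r$, with exceptional divisor $E$ and normal bundle $\mathcal N$:
$$b_*[\mathcal O_E(iE)]=\begin{cases}[\mathcal O_\Sigma],&i=0,\\0,&0<i<r,\\(-1)^{r-1}[\det\mathcal N],&i=r.\end{cases}\tag{8}$$
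They give $b_*[\mathcal O(iE)]=1$ for $0\le i<r$, and $b_*[\mathcal O(rE)]=1+(-1)^{r-1}[\det\mathcal N]$.

**Lemma 6.1.** *Let $k<n$, and let $\mu$ be a partition with at most $k$ parts. Then*
$$p_*\Big(s_\mu(F_k^*)+(1-\gamma_k\gamma_{k+1}^{-1})\sum_{r=1}^{\mu_k}\gamma_{k+1}^{2r}\,s_{\mu-(r^k)}(F_k^*)\Big)=s_\mu(F_{k+1}^*).$$

*Proof.* For $k+1\le c\le c_k$, let $Y_c$ parametrize a point of $X_{k+1}$ together with compatible spaces $V_{k,k},\dots,V_{k,c}$. Each $Y_c$ is a smooth tower over $OG_k$. The map $p$ factors as
$$X_k=Y_{c_k}\to Y_{c_k-1}\to\dots\to Y_{k+1}\to X_{k+1}.$$
For $c\le c_k-1=c_{k+1}$, put $u_c=(V_{k+1,c}/V_{k,c})^*$. Put $W=F_{k+1}^*+1$.

*Step 1: the first map.* It chooses a hyperplane $F_k$ in $V_{k,c_k-1}\oplus\mathbb Cf_{c_k}$. For any partition $\nu$ with at most $k$ parts, the relative Borel–Weil theorem pushes $s_\nu(F_k^*)$ forward to
$$s_\nu(V_{k,c_k-1}^*+1)=s_\nu(W-u_{c_k-1}).$$

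*Step 2: the middle maps.* Let $k+2\le c<c_k$. On $Y_{c-1}$ consider the composite
$$V_{k+1,c}\to V_{k+1,c-1}\to u_{c-1}^*.$$
It vanishes where $V_{k+1,c}=V_{k,c-1}\oplus\mathbb Cf_c$. This condition defines a section of the $\mathbb P^{k+1}$-bundle that chooses $V_{k+1,c}$. So the zero scheme is smooth of codimension $k+1$.

The variety $Y_c$ parametrizes the hyperplanes of $V_{k+1,c}$ killed by the composite. It is therefore the blow-up of this zero scheme, and $u_c=u_{c-1}(E)$. By (7) and (8), $s_\nu(W-u_c)$ pushes forward to $s_\nu(W-u_{c-1})$.

*Step 3: the last map.* On $OG_{k+1}$, the linear form $(f_{k+1},\cdot)$ restricted to $G_{k+1}$ has zero scheme
$$\Sigma=\{f_{k+1}\in G_{k+1}\}.$$
In skew-matrix coordinates near $\Sigma$, this says that one row vanishes. So $\Sigma$ is smooth of codimension $k$. Its normal bundle is $(G_{k+1}/\mathbb Cf_{k+1})^*$, with determinant $\gamma_{k+1}^2|_\Sigma$.

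Away from $\Sigma$, the space $K_k$ is the kernel of this linear form. Also $K_k$ determines $G_k$, because $G_k\oplus\mathbb Cf_{k+1}$ is the other maximal isotropic space containing it. So the irreducible variety of pairs $(G_k,K_k)$ is the closure of the graph of $G_{k+1}\mapsto K_k$. This is the blow-up of $\Sigma$, and
$$u:=u_{k+1}=\mathcal O(E)=\gamma_{k+1}\gamma_k^{-1}.$$
The map $b:Y_{k+1}\to X_{k+1}$ is its base change along the smooth map $X_{k+1}\to OG_{k+1}$.

Write $\gamma=\gamma_{k+1}$, and note that $1-\gamma_k\gamma_{k+1}^{-1}=[\mathcal O_E]$. Formulas (7) and (8) give
$$b_*s_\mu(W-u)=s_\mu(W-1)-\gamma^2s_{\mu-(1^k)}(W)[\mathcal O_\Sigma],$$
$$b_*\big([\mathcal O_E]\,s_\nu(W-u)\big)=\big(s_\nu(W)-\gamma^2s_{\nu-(1^k)}(W)\big)[\mathcal O_\Sigma].$$
In the second formula take $\nu=\mu-(r^k)$, multiply by $\gamma^{2r}$, and sum over $1\le r\le\mu_k$. The sum telescopes to $\gamma^2s_{\mu-(1^k)}(W)[\mathcal O_\Sigma]$. This cancels the last term of the first formula and leaves $s_\mu(W-1)=s_\mu(F_{k+1}^*)$. ∎

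**Proof of Proposition 4.3.** Let $\mu^{(k)}=(a_1+\dots+a_k,\ a_2+\dots+a_k,\ \dots,\ a_k)$, with $\mu^{(0)}$ empty. Lemma 6.1 says that
$$p_*\big(s_{\mu^{(k-1)}}(F_k^*)\,\kappa_k\big)=s_{\mu^{(k)}}(F_{k+1}^*).$$
Apply this for $k=1,\dots,n-1$, and put $\mu=\mu^{(n-1)}$. Lemma 5.1 and the projection formula give
$$\dim\bar A_\lambda=\chi\big(X_n,\ s_\mu(F_n^*)\,\gamma_m^{a_n}\big).$$

In type $D$ we have $X_n=OG_n$, and $F_n$ is the tautological bundle. The right side is $\dim V_\lambda$ by Borel–Weil–Bott.

In type $B$ we have $F_n=K_n$. As in Step 3, $X_n$ is the blow-up of $OG_{n+1}$ along a smooth center of codimension $n$. Since $\mu$ has at most $n-1$ parts, (7) and (8) push $s_\mu(K_n^*)$ forward to $s_\mu(G_{n+1}^*-1)$.

Intersection with a nondegenerate hyperplane identifies $OG_{n+1}$ with the variety of maximal isotropic subspaces of $\mathbb C^{2n+1}$. The tautological bundle of the latter has class $G_{n+1}-1$, and its spinor bundle is $\gamma_{n+1}$. Borel–Weil–Bott again gives $\dim V_\lambda$. ∎

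This completes the proofs of the Cartan property in types $B$ and $D$ and of Theorem A.

## 7. Singularities

It remains to prove that $\bigoplus_dA_{d\lambda}$ has rational singularities. We may take $\lambda$ as in (2).

**Lemma 7.1.** *All powers $\mathcal J_\lambda^d=\mathcal J_{d\lambda}$ are integrally closed.*

*Proof.* Since $\lambda$ is arbitrary, it suffices to treat $d=1$. Work near a point of $X$, and consider only the boundary components through it. We use the Newton polyhedron description of integral closure.

Let $D$ be an integral boundary divisor with $D\le\sum_kj_k(\Delta_k-\Delta_k')$ for some *real* numbers $j_k\in[0,a_k]$. We must find integers with the same property.

Along a component of $\Delta_k$, the inequality has the form
$$j_k\ge(\text{an integer})+(\text{a sum of some }j_l\text{ with }l<k).$$
Along any other component, it is an upper bound on a sum of some of the $j_l$.

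Choose $j'_1,j'_2,\dots$ successively as the least nonnegative numbers satisfying the inequalities of the first kind. They are integers, and $j'_k\le j_k$ by induction. So they also satisfy all the upper bounds. ∎

Let
$$\tilde C=\operatorname{Spec}_X\bigoplus_d\mathcal J_\lambda^d,\qquad C=\operatorname{Spec}\bigoplus_d\bar A_{d\lambda}.$$
By Lemma 7.1, $\tilde C$ is étale locally a normal toric variety. So it has rational singularities.

The sheaf $\mathcal J_\lambda$ is generated by $\bar A_\lambda$. Hence $\tilde C$ is closed in $X\times C$, and the projection $\pi:\tilde C\to C$ is proper. Lemma 5.1 says that $R\pi_*\mathcal O_{\tilde C}=\mathcal O_C$.

Kovács's criterion [K] states that if $\tilde C$ has rational singularities and $\mathcal O_C\to R\pi_*\mathcal O_{\tilde C}$ has a left inverse, then $C$ has rational singularities. It applies here.

By (3) and Proposition 4.3, the spaces $A_{d\lambda}(s)=A_\lambda(s)^d$ have dimension independent of $s\in\mathbb C$. They therefore form a flat family of graded algebras. The fiber at $0$ is $\mathbb C[C]$, and every other fiber is isomorphic to $\bigoplus_dA_{d\lambda}$.

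By Elkik [El], having rational singularities is an open condition on points of fibers in a flat family. Thus $\operatorname{Spec}\bigoplus_dA_{d\lambda}$ has rational singularities near its vertex. By the scaling action, it has them everywhere.

A graded ring with rational singularities is normal and Cohen–Macaulay, with negative $a$-invariant. This gives the remaining assertions of Theorem B. ∎
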